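# From Undirected to Directed Connectivity Augmentation: Beating Factor 2 for Every Connectivity

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider the Directed Connectivity Augmentation Problem (DCAP). Given a $k$-arc-connected digraph and a set of candidate arcs, it asks for as few candidates as possible whose addition makes the digraph $(k+1)$-arc-connected. The undirected counterpart now has approximation factors well below $2$. In the directed setting, progress on the classical factor $2$ has been confined to strong connectivity ($k=0$) and to cuts that form a tree.

We give a deterministic $101/51$-approximation for DCAP, with $k$ part of the input. The algorithm applies to covering any crossing family by arcs, and its guarantee holds against the cut relaxation. It stays below $2$ whenever the ratio between the largest and smallest cost is bounded. Like the approach of Cecchetto, Traub, and Zenklusen to the undirected problem, ours balances two rounding procedures and charges both losses and savings to the minimal deficient sets.

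## 1 Introduction

A basic task in network design is to make a network withstand one more failure. For digraphs, this is the *Directed Connectivity Augmentation Problem* (DCAP). The input is a $k$-arc-connected digraph $G=(V,E)$, where $k\ge 0$, and a set $L$ of further arcs on $V$, called *links*. The goal is a smallest set $F\subseteq L$ such that $(V,E\cup F)$ is $(k+1)$-arc-connected. Parallel arcs are allowed.

A link $(u,v)$ *covers* or *enters* a set $X$ if $u\notin X$ and $v\in X$. A solution must cover every set in
$$\mathcal F=\{\emptyset\ne X\subsetneq V : \text{exactly $k$ arcs of $G$ enter }X\}.$$
By submodularity, $\mathcal F$ is a *crossing family*: if $X,Y\in\mathcal F$ satisfy $X\cap Y\neq\emptyset$ and $X\cup Y\ne V$, then $X\cap Y$ and $X\cup Y$ belong to $\mathcal F$.

The problem is APX-hard already for $k=0$ [KRY95]. A $2$-approximation follows from work of Frank [Fra79] and Frederickson and JáJá [FJ81]. One fixes a root, covers the sets avoiding it optimally, does the same for the sets containing it, and takes the union.

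For undirected graphs, the factor $2$ was first beaten for tree augmentation, and later for arbitrary connectivity by Byrka, Grandoni, and Jabal Ameli [BGJ20]. Cecchetto, Traub, and Zenklusen [CTZ21] then carried the techniques for trees over to arbitrary connectivity and obtained the factor $1.393$.

The first of these steps has a directed analogue. Neuwohner, Silina, and Zlatin [NSZ26] gave a $(1.75+\varepsilon)$-approximation for Directed Tree Augmentation with bounded costs, which is the problem of covering a cross-free family. The second step faces a new obstacle. Undirected minimum cuts are described by a cactus, whereas a digraph can have exponentially many minimum cuts. To the best of our knowledge, no factor below $2$ was known for DCAP for any $k\geq 1$. We obtain one for all $k$ at once.

### 1.1 Our results

**Theorem 1.** *There is a deterministic polynomial-time $\frac{101}{51}$-approximation algorithm for DCAP, where $k$ is part of the input.*

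Note that $101/51<1.981$. We prove the theorem for every crossing family $\mathcal F$ of nonempty proper subsets of $V$.

Such a family is specified by *cut digraphs*. For each ordered pair $(a,b)$ of distinct vertices, we are given a digraph $D_{ab}$ on $V$ such that a set $X$ with $a\notin X$ and $b\in X$ lies in $\mathcal F$ if and only if no arc of $D_{ab}$ enters $X$. Every crossing family has such a description (see Section 5). For DCAP, we obtain $D_{ab}$ from $G$ by reversing $k$ arc-disjoint $a$-$b$ paths, which lowers the in-degree of each such set $X$ by exactly $k$.

Write $\delta^-(X)$ and $\delta^+(X)$ for the links entering and leaving $X$. We always assume that $L$ covers $\mathcal F$. The *cut relaxation* is
$$P(\mathcal F)=\{x\in[0,1]^L : x(\delta^-(X))\ge 1\ \text{ for all }X\in\mathcal F\}.$$

**Theorem 2.** *Given a crossing family $\mathcal F$ and link costs $c\in[1,B]^L$, one can compute in deterministic polynomial time a set $F\subseteq L$ covering $\mathcal F$ with*
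$$c(F)\le\Big(2-\frac1{50B+1}\Big)\cdot\min\{c^\top x: x\in P(\mathcal F)\}.$$

Theorem 1 follows by setting $B=1$. Theorem 2 also bounds the integrality gap of the cut relaxation. Links of cost zero can be allowed, because they can be bought beforehand. We do not obtain a constant below $2$ for unrestricted costs.

### 1.2 Further related results

If every arc is available as a link, DCAP is solvable in polynomial time [ET76, Fra92].

The case $k=0$ is the minimum-cost strongly connected spanning subgraph problem with costs $0$ and $1$. For that problem, Vetta [Vet01] gave a $3/2$-approximation when all arcs have cost $1$. Hershkowitz, Kehne, and Ravi [HKR20] rounded half-integral solutions within the same factor for arbitrary costs. A recent preprint of Hajiaghayi and Yun [HY26] announces improvements over the long-standing barriers for strongly connected spanning subgraphs. We claim no improvement for $k=0$. Our contribution concerns $k\ge1$ and general crossing families.

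The closest earlier rounding algorithm is due to Laekhanukit, Oveis Gharan, and Singh [LOS12]. It finds a $k$-arc-connected spanning subgraph whose size is within a factor $\min\{7/4,1+1/k\}$ of the minimum. The analysis compares the $O(|V|)$ fractional coordinates of an extreme point [MT04] with the lower bound $k|V|$ on the optimum. Hommelsheim and Kollenberg [HK26] use a similar comparison for undirected $2$-edge-connected subgraphs with bounded costs. In an augmentation problem this lower bound is unavailable, because the optimum can be arbitrarily small compared to $|V|$.

For undirected connectivity augmentation with arbitrary costs, Traub and Zenklusen [TZ23] gave a $(1.5+\varepsilon)$-approximation.

### 1.3 Organization of paper

Section 2 states the guarantees of our two rounding procedures and derives Theorem 2 from them. Sections 3 and 4 present and analyze the procedures. Section 5 shows that all steps take polynomial time.

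## 2 Overview of our approach

Our plan resembles that of [CTZ21], which builds on [Adj19, FGKS18, GKZ18]. There, the complexity of an instance is measured by its *terminals*, which correspond to the minimal deficient sets. Terminals have two roles:

- They pay for simplifying the instance and for repairing the cuts missed as a result.
- When parts of the instance are rounded independently, some links are paid for twice. Part of this payment is recovered by an analysis that assigns links to terminals.

The algorithm of [CTZ21] returns the better outcome of two *backbone procedures*. We also use two backbone procedures, one for each of the analogous roles in crossing families.

Call the members of $\mathcal F$ *cuts* and their complements *co-cuts*. The co-cuts also form a crossing family. We repeatedly use the following observation.

**Lemma 3.** *Let $X$ be a cut and $N$ a co-cut, neither contained in the other. Then $X\setminus N$ is a cut and $N\setminus X$ is a co-cut.*

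*Proof.* The cuts $X$ and $V\setminus N$ have intersection $X\setminus N\ne\emptyset$ and union $V\setminus(N\setminus X)\ne V$. ∎

Fix a root $r\in V$. Let $\mathcal F^-$ be the family of cuts avoiding $r$, and let $\mathcal F^+$ be the family of co-cuts avoiding $r$. A link set covers $\mathcal F$ if and only if it enters every member of $\mathcal F^-$ and leaves every member of $\mathcal F^+$. Both families are *intersecting*: with any two members that meet, they contain the intersection and the union.

By *reversal* we mean reversing all links and complementing all cuts. This yields an equivalent instance in which $\mathcal F^-$ and $\mathcal F^+$ are exchanged.

Each of the two families is well understood on its own. Call a family a *packing* if no link enters two of its members. For subfamilies of $\mathcal F^+$, we require instead that no link leaves two members.

**Theorem 4** (Frank [Fra79]; see also [Sch03])**.** *Let $\mathcal I$ be an intersecting family covered by $L$. Then $P(\mathcal I)$ is integral. Moreover, the minimum number of links covering $\mathcal I$ equals the maximum size of a laminar packing contained in $\mathcal I$.*

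**Definition 5** (sources, sinks, terminals)**.** The minimal members of $\mathcal F^-$ are the *sources*, and those of $\mathcal F^+$ are the *sinks*. Their numbers are $p$ and $q$, respectively. We select one vertex from each source and one from each sink. The selected vertices and the root are the *terminals*.

A source that meets a member of $\mathcal F^-$ is contained in it. In particular, the sources are pairwise disjoint. The analogous statements hold for sinks. Every cut and every co-cut contains a terminal.

A link is *one-sided* if it enters no member of $\mathcal F^-$ or leaves no member of $\mathcal F^+$. Let $L_{\rm one}$ be the set of one-sided links. The two backbone procedures have the following guarantees, for $c\in[1,B]^L$ and any $x\in P(\mathcal F)$.

**Lemma 6.** *One can efficiently compute a cover $F_1$ of $\mathcal F$ with*
$$c(F_1)\le c^\top x+B\cdot\big(x(L_{\rm one})+5(p+q)\big).$$

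**Lemma 7.** *One can efficiently compute a cover $F_2$ of $\mathcal F$ with*
$$c(F_2)\le 2c^\top x-\tfrac35\,x(L_{\rm one})-\tfrac15\max\{p,q\}.$$

*Proof of Theorem 2.* Let $x$ be an optimal solution of the cut relaxation, and set $\Delta=x(L_{\rm one})+10\max\{p,q\}$. The two lemmas give $c(F_1)\le c^\top x+B\Delta$ and $c(F_2)\le 2c^\top x-\Delta/50$. Hence
$$\min\{c(F_1),c(F_2)\}\le\frac{c(F_1)+50B\,c(F_2)}{50B+1}\le\frac{100B+1}{50B+1}\,c^\top x. \qquad\blacksquare$$

### 2.1 Grouping sets by their terminals

The *trace* of a set $Z\subseteq V\setminus\{r\}$ consists of the sources and sinks whose selected vertex lies in $Z$. We regard the sources and sinks as $p+q$ distinct objects, even if a source and a sink coincide as sets.

Let $\mathcal L$ be a laminar subfamily of $\mathcal F^-$ or of $\mathcal F^+$. Members with equal trace share a terminal, so they form a chain, which we call a *class*. The difference of two members of one class contains no terminal.

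**Lemma 8.** *At most $p+q$ classes of $\mathcal L$ have a trace of size at least two. The number of other classes is at most $p$ if $\mathcal L\subseteq\mathcal F^-$, and at most $q$ if $\mathcal L\subseteq\mathcal F^+$.*

*Proof.* The traces form a laminar family on $p+q$ objects. A laminar family on $n\geq 1$ objects has at most $n-1$ distinct members of size at least two. A trace of size one consists of a source if $\mathcal L\subseteq \mathcal F^-$, and of a sink if $\mathcal L\subseteq \mathcal F^+$. ∎

Thus the terminals can pay a constant for each class. In both procedures, the main task is to show that long classes cause no further loss.

### 2.2 Proof plan for Lemma 6

The cut relaxation is integral unless some link enters both a cut and a co-cut strictly inside that cut. We remove this pattern by setting aside certain cuts, which we call *secured*. They are chosen so that the remaining cuts still form a crossing family, which we then cover without loss.

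By Theorem 4, the number of links needed to cover the secured cuts afterwards is the total size of two laminar packings. We show that in each class of these packings, all but two members are served by one-sided links only. The definition of secured cuts and this bound are our main technical contribution.

### 2.3 Proof plan for Lemma 7

Suppose we round a fractional solution independently for $\mathcal F^-$ and $\mathcal F^+$. A link of value $z$ is then bought with probability $2z-z^2$. As in [LOS12], the total saving is large if the values are concentrated on few links.

To obtain such concentration, we let the two sides use different fractional solutions, tied together only on links that enter sources. In an extreme point, every step along a class accounts for a positive variable that is not tied. This leaves only $O(p+q)$ positive tied variables, however large $V$ is.

## 3 Reducing to an integral relaxation

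In this section we prove Lemma 6.

### 3.1 A sufficient condition for integrality

The next lemma is a variant of a theorem of Schrijver [Sch82], and its proof follows the method of Edmonds and Giles [EG77]. We include the proof because we must allow a set and its complement to both be in the family.

**Lemma 9.** *Let $\mathcal G$ be a crossing family covered by $L$. Suppose that there are no link $(u,v)$ and sets $X,N$ with*
$$X\in\mathcal G,\qquad V\setminus N\in\mathcal G,\qquad v\in N\subsetneq X,\qquad u\notin X. \tag{1}$$
*Then $P(\mathcal G)$ is integral.*

*Proof.* It suffices to show that $\min\{w^\top x:x\in P(\mathcal G)\}$ is an integer for every $w\in\mathbb Z^L$ [EG77]. The dual program is
$$\max\Big\{\sum_{X\in\mathcal G}y_X-\sum_{\ell\in L}\pi_\ell\ :\ \sum_{X:\,\ell\in\delta^-(X)}y_X-\pi_\ell\le w_\ell\ \ \forall \ell\in L,\quad y,\pi\ge0\Big\}.$$
Among its optimal solutions, choose one minimizing $\sum_X y_X\,|X|\,|V\setminus X|$. Let $\mathcal C$ be the support of $y$. For all sets $X,Y$ we have
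$$\chi^{\delta^-(X\cap Y)}+\chi^{\delta^-(X\cup Y)}\le\chi^{\delta^-(X)}+\chi^{\delta^-(Y)}. \tag{2}$$
Suppose $X,Y\in\mathcal C$ are incomparable, with $X\cap Y\ne\emptyset$ and $X\cup Y\neq V$. Move a small weight from $X$ and $Y$ to $X\cap Y$ and $X\cup Y$. By (2), the solution stays feasible and optimal, while the minimized sum strictly decreases. So no such pair exists, which means that $\mathcal C$ is cross-free.

Dropping the covering constraints outside $\mathcal C$ does not change the optimal value. It therefore suffices to show that the rows indexed by $\mathcal C$ form a totally unimodular matrix.

We represent $\mathcal C$ by a tree. For $X\in\mathcal C$, let $X^\circ$ be whichever of $X$ and $V\setminus X$ avoids $r$. These sets form a laminar family. The tree has one node for each member of $\mathcal C$, and a root node above all others. For distinct $X,Y\in\mathcal C$, node $X$ is below node $Y$ if $X^\circ\subsetneq Y^\circ$, or if $X^\circ=Y^\circ$ and $r\notin X$.

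Let $e_X$ be the edge between $X$ and its parent, directed downward if $r\notin X$ and upward otherwise. Map each vertex $v\in V$ to the lowest node $X$ with $v\in X^\circ$, or to the root node if there is none. This construction has two properties:

1. The vertices mapped to the head side of $e_X$ are exactly those of $X$.
2. If $X,Y\in\mathcal C$ are complementary, then $e_X$ and $e_Y$ have the same tail.

Consider a link $(u,v)$ and the tree path from the image of $u$ to the image of $v$. By the first property, the link covers $X\in \mathcal C$ exactly when the path traverses $e_X$ forward.

Suppose the path traverses $e_X$ forward and later traverses $e_Y$ backward. Then $N=V\setminus Y$ satisfies $v\in N\subseteq X$, and $u\notin X$. We cannot have $N=X$, because a path containing two edges with a common tail traverses the backward one first. Hence (1) holds, a contradiction.

The forward edges therefore form a final segment of the path. Thus every column of our matrix is the incidence vector of a directed path in the tree. Such a matrix is a network matrix and hence totally unimodular (see [Sch03]). ∎

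### 3.2 Secured cuts

Deleting just the cuts $X$ that occur in (1) need not leave a crossing family. We therefore delete a larger collection.

Let $\ell=(u,v)$ be a link for which some co-cut contains $v$ but not $u$. Such co-cuts are closed under intersection, so there is a smallest one, which we denote by $N_\ell$. Choose a terminal $t_\ell\in N_\ell$ and set
$$I_\ell=\{t_\ell\}\cup\bigcup\{X\in\mathcal F: t_\ell\in X\subseteq N_\ell\}.$$
All cuts in this union contain $t_\ell$ and avoid $u$. Hence $I_\ell$ is a cut or equals $\{t_\ell\}$. In both cases $I_\ell\subseteq N_\ell$.

**Definition 10** (secured cut)**.** The link $\ell=(u,v)$ *secures* a cut $X$ if
$$u\notin X,\qquad X\cap I_\ell\ne\emptyset,\qquad X\not\subseteq N_\ell .$$
A link for which $N_\ell$ does not exist secures nothing. We denote by $\mathcal F'$ the family of cuts that no link secures.

**Lemma 11.** *Let $\ell=(u,v)$ be a link for which $N_\ell$ exists, and let $X$ be a cut.*

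*(i) If $\ell$ secures $X$, then $\ell$ covers $X$.*

*(ii) If $X\subseteq N_\ell$ and $X\cap I_\ell\ne\emptyset$, then $X\subseteq I_\ell$.*

*Proof.* (i) Suppose $v\notin X$. Then neither of $X$ and $N_\ell$ contains the other, so $N_\ell\setminus X$ is a co-cut by Lemma 3. It contains $v$ and avoids $u$. It is strictly smaller than $N_\ell$ because $X$ meets $I_\ell$. This contradicts the choice of $N_\ell$.

(ii) If $t_\ell\in X$, this holds by definition. Otherwise $I_\ell\neq\{t_\ell\}$, so $I_\ell$ is a cut. The cuts $X$ and $I_\ell$ meet, and both avoid $u$. Thus $X\cup I_\ell$ is a cut inside $N_\ell$ containing $t_\ell$, and so it is contained in $I_\ell$. ∎

**Lemma 12.** *The family $\mathcal F'$ is crossing, and $P(\mathcal F')$ is integral.*

*Proof.* Let $X,Y\in\mathcal F'$ with $X\cap Y\ne\emptyset$ and $X\cup Y\ne V$. Then $X\cap Y$ and $X\cup Y$ are cuts. We show that no link $\ell=(u,v)$ secures either of them.

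Suppose $\ell$ secures $X\cap Y$. One of the two sets, say $X$, avoids $u$. As a superset of $X\cap Y$, it meets $I_\ell$ and is not contained in $N_\ell$. So $\ell$ secures $X$, a contradiction.

Suppose $\ell$ secures $X\cup Y$. Both sets avoid $u$, and one of them, say $X$, meets $I_\ell$. Since $X$ is not secured, we have $X\subseteq N_\ell$, and Lemma 11(ii) gives $X\subseteq I_\ell$. Then $Y$ also meets $I_\ell$. Since $Y$ is not secured, $Y\subseteq N_\ell$. Thus $X\cup Y\subseteq N_\ell$, again a contradiction.

For integrality, we check the condition of Lemma 9. Suppose (1) holds for $\mathcal G=\mathcal F'$ and a link $\ell=(u,v)$. Then $N$ is a co-cut containing $v$ but not $u$. Hence $I_\ell\subseteq N_\ell\subseteq N\subsetneq X$, so $\ell$ secures $X$. This contradicts $X\in\mathcal F'$. ∎

### 3.3 Packings of secured cuts

We first show that cuts and co-cuts alternate along each class of a packing of secured cuts.

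**Lemma 13.** *Let $X'\subseteq X$ be cuts such that $X\setminus X'$ contains no terminal. If a link $\ell$ secures $X$ but does not cover $X'$, then $X'\subseteq N_\ell\subseteq X$.*

*Proof.* Let $\ell=(u,v)$. The set $X\cap I_\ell$ contains a terminal. This is clear if $I_\ell=\{t_\ell\}$. Otherwise, $X$ and $I_\ell$ are cuts that meet and avoid $u$, so their intersection is a cut and contains a terminal.

By assumption, this terminal lies in $X'$. So $X'$ meets $I_\ell$ and avoids $u$. By Lemma 11(i), $\ell$ does not secure $X'$. It follows that $X'\subseteq N_\ell$.

We have $X\not\subseteq N_\ell$ because $\ell$ secures $X$. If also $N_\ell\not\subseteq X$, then $X\setminus N_\ell$ is a cut by Lemma 3. This cut lies in $X\setminus X'$ and so contains no terminal, which is impossible. ∎

Call a laminar packing $\mathcal P\subseteq\mathcal F^-$ *alternating* if, for any two members $Z\subsetneq Z'$ of one class, some $N\in\mathcal F^+$ satisfies $Z\subseteq N\subseteq Z'$. For packings in $\mathcal F^+$, exchange the two families in this definition.

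Let $L^-$ be the set of links that enter some member of $\mathcal F^-$ and leave no member of $\mathcal F^+$. Let $L^+$ be the set of links that leave some member of $\mathcal F^+$ and enter no member of $\mathcal F^-$. These are disjoint subsets of $L_{\rm one}$.

**Lemma 14.** *Let $x\in P(\mathcal F)$, and let $\mathcal P$ be an alternating laminar packing. Then*
$$|\mathcal P|\le\begin{cases}x(L^-)+3p+2q&\text{if }\mathcal P\subseteq\mathcal F^-,\\ x(L^+)+2p+3q&\text{if }\mathcal P\subseteq\mathcal F^+.\end{cases}$$

*Proof.* By reversal, it suffices to treat $\mathcal P\subseteq\mathcal F^-$. In a class $Z_1\subsetneq\dots\subsetneq Z_m$, call $Z_i$ *deep* if $i\le m-2$.

We claim that every link $\ell=(u,v)$ entering a deep set $Z_i$ lies in $L^-$. Since $\mathcal P$ is a packing, $\ell$ does not enter $Z_{i+1}$, so $u\in Z_{i+1}$. Choose $N\in\mathcal F^+$ with $Z_{i+1}\subseteq N\subseteq Z_{i+2}$.

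Suppose $\ell$ leaves some $T\in\mathcal F^+$. Both $T$ and $N$ contain $u$, so $T'=T\cap N$ belongs to $\mathcal F^+$. We have $u\in T'\setminus Z_i$ and $v\in Z_i\setminus T'$. By Lemma 3, $T'\setminus Z_i$ is a co-cut, and hence contains a terminal. However, it lies in $Z_{i+2}\setminus Z_i$, which contains none. This proves the claim.

The sets $\delta^-(Z)$ for $Z\in\mathcal P$ are disjoint, and each has $x$-value at least $1$. So there are at most $x(L^-)$ deep sets.

It remains to count the other sets, of which each class has at most two. If a class has at least two members, its largest member contains a set of $\mathcal F^+$. Its trace then contains both a source and a sink. Hence a class whose trace has size one has only one member. By Lemma 8, at most $p+2(p+q)$ sets are not deep. ∎

### 3.4 Proof of Lemma 6

We have $x\in P(\mathcal F)\subseteq P(\mathcal F')$. By Lemma 12, a minimum-cost vertex of $P(\mathcal F')$ yields a set $F_0\subseteq L$ that covers $\mathcal F'$ and satisfies $c(F_0)\le c^\top x$. Every cut not covered by $F_0$ is secured by some link.

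Let $\mathcal R^-$ consist of the members of $\mathcal F^-$ that $F_0$ does not enter. Let $\mathcal R^+$ consist of the members of $\mathcal F^+$ that $F_0$ does not leave. By (2) and its reversed form, both families are intersecting. Compute a minimum-cardinality link set $F^-$ entering all members of $\mathcal R^-$, and a minimum-cardinality link set $F^+$ leaving all members of $\mathcal R^+$. We return
$$F_1=F_0\cup F^-\cup F^+,$$
which covers $\mathcal F$.

By Theorem 4, there are laminar packings $\mathcal P^-\subseteq\mathcal R^-$ and $\mathcal P^+\subseteq\mathcal R^+$ with $|\mathcal P^-|=|F^-|$ and $|\mathcal P^+|=|F^+|$. We check that both are alternating. Let $Z\subsetneq Z'$ belong to one class.

- Suppose $Z,Z'\in\mathcal P^-$. Some link $\ell$ secures $Z'$. It enters $Z'$ by Lemma 11(i), so it does not enter $Z$. Lemma 13 gives $Z\subseteq N_\ell\subseteq Z'$. The co-cut $N_\ell$ avoids $r$ and thus lies in $\mathcal F^+$.

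- Suppose $Z,Z'\in\mathcal P^+$. Some link $\ell$ secures the cut $V\setminus Z$. It leaves $Z$, so it does not leave $Z'$. Apply Lemma 13 with $X=V\setminus Z$ and $X'=V\setminus Z'$. This gives $Z\subseteq V\setminus N_\ell\subseteq Z'$. The cut $V\setminus N_\ell$ avoids $r$ and thus lies in $\mathcal F^-$.

Lemma 14 now yields
$$|F^-|+|F^+|\le x(L^-)+x(L^+)+5(p+q)\le x(L_{\rm one})+5(p+q).$$
Each of these links costs at most $B$, and the bound on $c(F_1)$ follows. ∎

## 4 Saving on links that enter sources

In this section we prove Lemma 7. Reversal exchanges $p$ and $q$ and preserves $L_{\rm one}$, so we may assume $p\ge q$.

### 4.1 An LP relaxation with few tied variables

Let $M$ be the set of links outside $L_{\rm one}$ that enter a source. Each link $\ell\in M$ has a single variable $z_\ell$. Every other link has two variables, $a_\ell$ and $b_\ell$. Consider the linear program
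$$\begin{aligned}
\min\quad&\sum_{\ell\in L\setminus M}c_\ell(a_\ell+b_\ell)+\sum_{\ell\in M}\big(2c_\ell-\tfrac25\big)z_\ell\\
&a(\delta^-(X)\setminus M)+z(\delta^-(X)\cap M)\ge1&&\forall X\in\mathcal F^-,\\
&b(\delta^+(T)\setminus M)+z(\delta^+(T)\cap M)\ge1&&\forall T\in\mathcal F^+,\\
&a,b,z\ge0.
\end{aligned}\tag{3}$$

**Lemma 15.** *For every $x\in P(\mathcal F)$, the optimal value of (3) is at most $2c^\top x-\frac35x(L_{\rm one})-\frac25p$.*

*Proof.* Set $z_\ell=x_\ell$ for $\ell\in M$. For $\ell\notin M$, set $a_\ell=x_\ell$ if $\ell$ enters a member of $\mathcal F^-$, and set $b_\ell=x_\ell$ if $\ell$ leaves a member of $\mathcal F^+$. All other variables are zero.

This solution is feasible, and it pays for each one-sided link at most once. Since $c\ge1$, its value is at most
$$2c^\top x-x(L_{\rm one})-\tfrac25x(M).$$
The sources are disjoint, so the links entering them have total $x$-value at least $p$. All these links lie in $M\cup L_{\rm one}$. Hence $x(M)\ge p-x(L_{\rm one})$, which gives the bound. ∎

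**Lemma 16.** *Every vertex $(a,b,z)$ of the feasible region of (3) satisfies $|\operatorname{supp}(z)|\le3p+2q$.*

*Proof.* We begin with a standard uncrossing argument. Call a set *tight* if its constraint holds with equality. Its *row* is the coefficient vector of that constraint, restricted to the positive variables. Say that two sets *overlap* if they meet and are incomparable.

If $X,Y\in\mathcal F^-$ are tight and overlap, then (2) shows that $X\cap Y$ and $X\cup Y$ are tight. It also shows that their rows have the same sum as the rows of $X$ and $Y$.

Take a maximal laminar family of tight sets in $\mathcal F^-$. Its rows span the rows of all tight sets in $\mathcal F^-$. Otherwise, choose a tight set $X$ whose row is outside the span and which overlaps as few members as possible. By maximality, $X$ overlaps some member $Y$. Each of $X\cap Y$ and $X\cup Y$ overlaps only members that overlap $X$, and neither overlaps $Y$. So their rows are in the span, and then so is the row of $X$, a contradiction.

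Passing to a basis, we obtain a laminar family $\mathcal L^-\subseteq\mathcal F^-$ of tight sets whose rows are linearly independent and span all tight rows from $\mathcal F^-$. We obtain $\mathcal L^+\subseteq\mathcal F^+$ in the same way. Since $(a,b,z)$ is a vertex,
$$|\operatorname{supp}(a)|+|\operatorname{supp}(b)|+|\operatorname{supp}(z)|\le|\mathcal L^-|+|\mathcal L^+|. \tag{4}$$

Within either family, the supports of any two rows are incomparable. Indeed, the positive variables in each support sum to $1$, so containment would force the rows to be equal. We use this to bound the first two terms of (4) from below.

*The variables $a$.* Group the members of $\mathcal L^-$ by the sources they contain. Each group is a chain. There are at most $2p$ groups, since they correspond to a laminar family of nonempty sets of sources.

Let $X'\subsetneq X$ be consecutive in a group. Some link $\ell=(u,v)$ has a positive variable in the row of $X$ but not in the row of $X'$. Then $v\in X\setminus X'$. A source containing $v$ would be contained in $X$, and hence in $X'$, which is impossible. So $\ell\notin M$ and $a_\ell>0$.

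Moreover, $X$ is the smallest member of $\mathcal L^-$ containing $v$. A smaller one cannot contain $X'$, because $X'$ and $X$ are consecutive. It cannot be disjoint from $X'$ either, because it contains a source. Hence different consecutive pairs give different links, and
$$|\operatorname{supp}(a)|\ge|\mathcal L^-|-2p. \tag{5}$$

*The variables $b$.* By Lemma 8, the family $\mathcal L^+$ has at most $p+2q$ classes. Let $T'\subsetneq T$ be consecutive in a class. Some link $\ell=(u,v)$ has a positive variable in the row of $T'$ but not in the row of $T$. Then $u\in T'$ and $v\in T\setminus T'$.

Suppose $\ell$ enters a source $C$, and let $Z\in\{T',T\}$. We have $u\in Z\setminus C$. If $C\not\subseteq Z$, then $C\setminus Z\in\mathcal F^-$ by Lemma 3, and the minimality of $C$ gives $C\cap Z=\emptyset$. Thus $C$ is contained in $Z$ or disjoint from it. Since $v\in C$ and $v\in T\setminus T'$, we conclude that $C\subseteq T\setminus T'$. But $T\setminus T'$ contains no terminal, a contradiction. So $\ell\notin M$ and $b_\ell>0$.

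As before, $T$ is the smallest member of $\mathcal L^+$ containing $v$. A smaller one would either lie strictly between $T'$ and $T$, or lie in $T\setminus T'$ and contain a terminal. Hence
$$|\operatorname{supp}(b)|\ge|\mathcal L^+|-(p+2q). \tag{6}$$

Subtracting (5) and (6) from (4) proves the lemma. ∎

### 4.2 Proof of Lemma 7

Compute an optimal vertex $(a,b,z)$ of (3), and let $\nu$ be its value. All objective coefficients are positive, so no coordinate exceeds $1$.

By Theorem 4, the vector $(a,z)\in[0,1]^L$ is a convex combination of incidence vectors of link sets that enter every member of $\mathcal F^-$. Likewise, $(b,z)$ is a convex combination of incidence vectors of link sets that leave every member of $\mathcal F^+$. We compute such combinations with at most $|L|+1$ terms each. The union of one set from each combination covers $\mathcal F$. Let $F_2$ be the cheapest such union.

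To bound $c(F_2)$, draw the two sets independently, using the coefficients as probabilities. A link $\ell\notin M$ lies in the union with probability at most $a_\ell+b_\ell$. A link $\ell\in M$ lies in it with probability $2z_\ell-z_\ell^2$. From $c_\ell\ge1$ and $(z_\ell-\frac15)^2\ge0$ we get
$$c_\ell(2z_\ell-z_\ell^2)\le2c_\ell z_\ell-z_\ell^2\le\big(2c_\ell-\tfrac25\big)z_\ell+\tfrac1{25}.$$
We apply this inequality to the links with $z_\ell>0$, as the other links of $M$ contribute nothing. The cost of $F_2$ is at most the expected cost of the union. Lemmas 15 and 16, together with $q\le p$, therefore give
$$\begin{aligned}
c(F_2)&\le\nu+\tfrac1{25}|\operatorname{supp}(z)|\\
&\le2c^\top x-\tfrac35x(L_{\rm one})-\tfrac25p+\tfrac1{25}(3p+2q)\\
&\le2c^\top x-\tfrac35x(L_{\rm one})-\tfrac15p. \qquad\blacksquare
\end{aligned}$$

## 5 Efficient implementation

It remains to check that both procedures run in polynomial time.

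**Finding cuts.** Let $A$ and $Z$ be disjoint nonempty vertex sets, and pick $a\in A$ and $b\in Z$. A cut containing $Z$ and avoiding $A$ exists if and only if $D_{ab}$ has no path from $A$ to $Z$. In that case, the smallest such cut consists of the vertices that reach $Z$. The largest consists of the vertices not reachable from $A$. These graph searches determine the sources, the sinks, the one-sided links, and the sets $N_\ell$ and $I_\ell$.

**Derived families.** To describe the cuts not covered by a link set, add those links to every $D_{ab}$. After reversal, the cut digraph for $(a,b)$ is $D_{ba}$ with all arcs reversed.

We now construct cut digraphs for $\mathcal F'$. Fix a pair $(a,b)$ and a vertex $w\ne a$. We compute the smallest member $Y_w$ of $\mathcal F'$ that contains $b$ and $w$ and avoids $a$, or determine that none exists.

Start with the smallest such member $Y$ of $\mathcal F$. If a link $(u,v)$ secures $Y$, then it secures every larger cut avoiding $u$. Hence $Y_w$ must contain $u$. We replace $Y$ by the smallest cut that contains $Y\cup\{u\}$ and avoids $a$, and repeat. After at most $|V|$ steps, either we have found $Y_w$, or a required cut does not exist, in which case $Y_w$ does not exist.

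If $Y_w$ exists, let $D'_{ab}$ contain the arcs $(w',w)$ for all $w'\in Y_w\setminus\{w\}$. Otherwise, let it contain the arc $(a,w)$. A set $X$ with $a\notin X$ and $b\in X$ is entered by no arc of $D'_{ab}$ exactly when $Y_w$ exists and lies in $X$ for every $w\in X$. In that case $X=\bigcup_{w\in X}Y_w$, which belongs to $\mathcal F'$ because $\mathcal F'$ is crossing. The converse follows from the minimality of the sets $Y_w$. The construction in this paragraph also shows that every crossing family has cut digraphs.

**Linear programs.** For $y\in\mathbb Q_{\ge0}^L$, we can minimize $y(\delta^-(X))$ over the cuts with $a\notin X$ and $b\in X$ by one minimum cut computation. The links get capacities $y$, and the arcs of $D_{ab}$ get infinite capacity. Using all pairs $(a,b)$ separates over $P(\mathcal F)$. The pairs with $a=r$ give the constraints for $\mathcal F^-$, and those with $b=r$ give the constraints for $\mathcal F^+$. The same method applies to the derived families.

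Thus every linear program we use has a polynomial-time separation oracle. The ellipsoid method then finds optimal vertices, as well as the convex combinations of Section 4.2, in polynomial time [GLS93, Sections 6.4 and 6.5]. This completes the proofs of Lemmas 6 and 7, and hence of Theorems 1 and 2.
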